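\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ext}{\operatorname{ext}}

\begin{document}

\title{Lipschitz maps from spaces of type 2 into Hilbert space need not extend}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Maurey's extension theorem has no Lipschitz analogue, even for maps into Hilbert space. Every non-superreflexive Banach space, including James's space of type 2, has a subset carrying a bounded Lipschitz map into $\ell_2$ with no $\alpha$-H\"older extension for any $\alpha>1/2$. The proof uses equal-signs-additive sequences. We also construct uniformly convex spaces of type 2 in which Lipschitz extension fails, and which therefore do not have Markov type 2. Finally, we prove a converse to Ball's extension theorem for $\ell_2$-powers of arbitrary metric spaces.
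\end{abstract}

{\small\noindent{\bf Keywords:} equal-signs-additive sequence; graph of large girth; Lipschitz extension; Markov type; superreflexive Banach space}

\section{Introduction}

A central question in the nonlinear geometry of Banach spaces is to determine the pairs $(X,Y)$ for which every Lipschitz map from a subset of $X$ into $Y$ has a Lipschitz extension to $X$. For linear maps the model result is Maurey's theorem \cite{Mau74}: if $X$ has type 2 and $Y$ has cotype 2, then every bounded operator from a subspace of $X$ into $Y$ extends to $X$. The purpose of this paper is to show that the Lipschitz version of this theorem is false for $Y=\ell_2$. It fails in every non-superreflexive space (Theorem~\ref{T:Main}), and also in some uniformly convex spaces of type 2 (Theorem~\ref{T:UC}).

The search for a nonlinear Maurey theorem goes back to Johnson and Lindenstrauss \cite{JL84} and to Ball \cite{Bal92}, who introduced the following notion for this purpose.

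\begin{definition}[\cite{Bal92}]
A metric space $(\M,d)$ has {\it Markov type $p$} if there is $K<\infty$ such that
\[\E\, d(x_{Z_t},x_{Z_0})^p\le K^p\,t\,\E\, d(x_{Z_1},x_{Z_0})^p\]
for all $t\in\N$, all $x_1,\dots,x_k\in\M$, and all Markov chains $(Z_t)$ on $\{1,\dots,k\}$ with a symmetric transition matrix and uniform initial distribution. The least such $K$ is denoted by $M_p(\M)$.
\end{definition}

Let $\ext(\M)$ be the infimum of those $K$ for which every $1$-Lipschitz map from a subset of $\M$ into $\ell_2$ has a $K$-Lipschitz extension to $\M$. Ball proved that, with an absolute constant $C$,
\begin{equation}\label{E:Ball}
\ext(\M)\le C\,M_2(\M),
\end{equation}
and obtained a similar result for all $2$-uniformly convex targets. Naor, Peres, Schramm, and Sheffield \cite{NPSS06} proved that a Banach space with modulus of smoothness of power type $p$ has Markov type $p$. This gives the nonlinear Maurey theorem for $2$-uniformly smooth $X$ and $2$-uniformly convex $Y$.

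The assumption on $Y$ cannot be weakened to cotype 2. Mendel and Naor \cite{MN13}, using a construction of Kalton, showed that extension fails for $X=\ell_2$ and a certain subspace $Y$ of $\ell_1$. It holds for $X=\ell_2$ and $Y=\ell_1$ by the recent preprint \cite{OAI26b}. As far as we know, the corresponding question about $X$ has remained open.

\begin{problem}[The nonlinear Maurey problem for Hilbert targets]\label{P:Maurey}
Let $X$ have type $2$. Does every Lipschitz map from a subset of $X$ into $\ell_2$ have a Lipschitz extension to $X$?
\end{problem}

The closest earlier result is in a preprint of OpenAI \cite{OAI26a}: a Banach space of Markov type $p>1$ is superreflexive. Thus \eqref{E:Ball} does not apply to the nonreflexive space of type 2 constructed by James \cite{Jam78}. This does not answer Problem~\ref{P:Maurey}, because \eqref{E:Ball} gives only a sufficient condition for extension. The classical examples of non-extendable maps into $\ell_2$, such as those in \cite{JL84,Nao01}, rely on the failure of type 2.

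For a map $F$ between metric spaces we write
\[\omega_F(t)=\sup\{d(F(x),F(y)):d(x,y)\le t\}.\]
Our first result answers Problem~\ref{P:Maurey} in the negative.

\begin{theorem}\label{T:Main}
Let $X$ be a non-superreflexive Banach space and $1\le q\le2$. There are a set $Z\subset X$ and a bounded Lipschitz map $f:Z\to\ell_q$ such that every extension $F:X\to\ell_q$ of $f$ satisfies
\[\inf_{0<t\le1}t^{-1/2}\omega_F(t)>0.\]
In particular, $f$ has no $\alpha$-H\"older extension for any $\alpha\in(1/2,1]$.
\end{theorem}

For $q=2$ the exponent is optimal. Indeed, a bounded Lipschitz map is $\frac12$-H\"older, and $\frac12$-H\"older maps into $\ell_2$ extend from any subset of any metric space \cite{Min70}.

On the other hand, a superreflexive space $X$ has an equivalent norm with modulus of smoothness of power type $p$ for some $p\in(1,2]$ \cite{Pis75}. It therefore has Markov type $p$, and, as in \cite{Nao01,NPSS06}, one can apply \eqref{E:Ball} to the metric $\|x-y\|^{p/2}$. We obtain a metric characterization.

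\begin{corollary}
A Banach space $X$ is superreflexive if and only if there is $\alpha\in(1/2,1]$ such that every $\alpha$-H\"older map from a subset of $X$ into $\ell_2$ has an $\alpha$-H\"older extension to $X$.
\end{corollary}

One might hope that the lack of superreflexivity is the only obstacle, both in Problem~\ref{P:Maurey} and in the passage from type 2 to Markov type 2. Our second result shows that this is not so.

\begin{theorem}\label{T:UC}
For every $p\in(1,2)$ there is a uniformly convex Banach space $X$ of type $2$ with the following properties.
\begin{itemize}
\item[{\rm(1)}] For each $1\le q\le2$ there is a bounded Lipschitz map from a subset of $X$ into $\ell_q$ all of whose extensions $F:X\to\ell_q$ satisfy $\inf_{0<t\le1}t^{-p/2}\omega_F(t)>0$.
\item[{\rm(2)}] $X$ has Markov type $p$, but does not have Markov type $p_1$ for any $p_1\in(p,2]$.
\end{itemize}
\end{theorem}

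Our third result says that Ball's condition is necessary for extension, once one passes to powers of the space. For a metric space $\M$ with a base point $o$, let $\ell_2(\M)$ be the set of sequences $(x_i)$ in $\M$ with $\sum d(x_i,o)^2<\infty$, equipped with the metric $(\sum d(x_i,y_i)^2)^{1/2}$.

\begin{theorem}\label{T:Converse}
There is an absolute constant $C$ such that, for every metric space $\M$ with at least two points,
\[C^{-1}M_2(\M)\le\ext(\ell_2(\M))\le C\,M_2(\M).\]
\end{theorem}

Our starting point is the method of Ostrovskii and Randrianantoanina \cite{OR17}, who embedded diamond graphs of arbitrary branching into all non-superreflexive spaces. They work in a space with an equal-signs-additive (ESA) basis, and use vectors made of many consecutive blocks with zero sum. Upper estimates then come from the invariance of the norm, and lower estimates come from erasing blocks. We use this method to assign vectors to the edges of a graph of large girth so that the sum along a short path of length $\ell$ has norm much larger than $\sqrt\ell$. In Section~\ref{S:Crit} we show that such an assignment produces a non-extendable map. This criterion is common to all three theorems.

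ESA norms were applied to Markov type in \cite{OAI26a}, and the two lemmas of Section~\ref{S:Main} are essentially contained in that paper. We include their proofs because we need an estimate for all short paths from most vertices, whereas the result in \cite{OAI26a} is stated for a random walk. In Section~\ref{S:UC} we use a different arrangement of zero-sum blocks, inside a space of Pisier and Xu \cite{PX87}. Theorem~\ref{T:Converse} is proved in Section~\ref{S:Conv}.

We leave the following question open. By Theorem~\ref{T:Converse}, the answer is positive if $\ell_2(X)$ is isomorphic to a subspace of $X$.

\begin{problem}
Does every Banach space $X$ with $\ext(X)<\infty$ have Markov type $2$?
\end{problem}

\section{Preliminaries}

Banach spaces are real; complex spaces are regarded as real ones except when we interpolate. We refer to \cite{Pis16} for type, superreflexivity, and finite representability.

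\subsection{ESA norms}

A norm on $c_{00}$ is {\it invariant under spreading} (IS) if inserting zeros into a sequence does not change its norm. It is {\it subadditive} (SA) if replacing two adjacent entries $a,b$ by $a+b,0$ never increases the norm. It is {\it equal-signs-additive} (ESA) if this replacement preserves the norm whenever $ab\ge0$.

\begin{theorem}[Brunel and Sucheston \cite{BS75,BS76}; see {\cite[Section 2.1]{OR17}}]\label{T:BS}
A norm is ESA if and only if it is SA, and such a norm is IS. For every non-superreflexive space $X$ there is an ESA norm on $c_{00}$ which is finitely representable in $X$.
\end{theorem}

In particular, erasing a block of consecutive entries with zero sum does not increase an ESA norm. Let $\lambda_k$ be the norm of $(1,-1,\dots,1,-1)$, with $k$ pairs. By IS and the triangle inequality, $\lambda_{2k}\le2\lambda_k$.

\subsection{Graphs and their abelian covers}

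Let $G=(V,E)$ be a finite graph in which each edge $e$ has a fixed orientation, from $e^-$ to $e^+$. We write $|\cdot|_1$, $|\cdot|_2$, and $\langle\cdot,\cdot\rangle$ for the usual norms and inner product on $\R^E$. Define $\partial:\R^E\to\R^V$ by $\partial e=e^+-e^-$. A {\it path} has no repeated vertices. We identify a path with the sum of its edges in $\R^E$, each taken with the sign given by the direction of travel.

Suppose that $G$ is connected, and fix $v_0\in V$. Let $\Gamma$ be the set of all $c\in\Z^E$ such that $\partial c=v-v_0$ for some $v\in V$, and write $\pi(c)=v$. The map $\pi:\Gamma\to V$ is onto, and its fibers are cosets of the abelian group $\Lambda=\Z^E\cap\ker\partial$. For $U\subset V$ we put $\Gamma_U=\pi^{-1}(U)$.

The set $\Gamma$ is the vertex set of the maximal abelian cover of $G$. Related covers were used in \cite{AGS12,Ost12} to embed graphs of large girth, and in \cite{OAI26a} to lift Markov chains.

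\begin{observation}\label{O:Path}
Suppose that $G$ has girth greater than $N$. If $c,c'\in\Gamma$ are distinct and $|c-c'|_1\le N$, then $\pi(c)\ne\pi(c')$ and $c-c'$ is a path from $\pi(c')$ to $\pi(c)$.
\end{observation}

Indeed, the support of $c-c'$ is a forest, and $\partial$ is injective on vectors supported on a forest. So $\pi(c)\ne\pi(c')$. These vertices lie in one component of the forest, since $\partial(c-c')$ has zero sum on each component. The path joining them has the same boundary as $c-c'$, and hence equals $c-c'$.

We call $U\subset V$ {\it large} if $|U|\ge\frac{159}{160}|V|$. If a disconnected graph has a large set $U$, then the part of $U$ in some component is large in that component. We shall use the fact that $4$-regular graphs of arbitrarily large girth exist. For example, since free groups are residually finite, one can take Cayley graphs of finite quotients of the free group on two generators.

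\section{A criterion for non-extendability}\label{S:Crit}

In this section $G$ is connected and $4$-regular. We denote by $L_q$ the space of complex functions on $\{-1,1\}^E$, with the $L_q$-norm for the uniform probability measure. Given $\tau>0$, for $c\in\Z^E$ we put $\chi_c(\ep)=\exp(i\tau\langle\ep,c\rangle)$. Then
\begin{equation}\label{E:chi}
\|\chi_c-\chi_{c'}\|_{L_2}\le\min\{2,\ \tau|c-c'|_2\}.
\end{equation}
Thus $\chi$ changes by about $\tau$ along an edge, but by at most $\tau\sqrt\ell$ along a path of length $\ell$. We shall prescribe $\chi$ only over a sparse set of vertices, and show that every extension must still change by a multiple of $\tau$ along some edge. The reason is that random signs on the edges are far from being a gradient.

\subsection{The criterion in metric spaces}

Let $E_U$ be the set of edges with both ends in $U$.

\begin{lemma}\label{L:Grad}
Let $U$ be large, and for each $v\in U$ let $\varphi_v$ be a real function on $\{-1,1\}^E$. Then there is $e\in E_U$ such that
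\[\E\,|\ep_e-(\varphi_{e^+}-\varphi_{e^-})|\ge\frac1{80}.\]
\end{lemma}

\begin{proof}
Put $m=|E|=2|V|$. Let $D(\ep)$ be the minimum, over all $\psi:V\to\Z$, of the number of edges with $\ep_e\ne\psi(e^+)-\psi(e^-)$. A vector $\ep$ is determined by the set $S$ of these exceptional edges, by its values on $S$, and by its values on a fixed spanning forest of $(V,E\setminus S)$. Hence the number of $\ep$ with $D(\ep)\le m/20$ is at most
\[2^{|V|-1}\sum_{j\le m/20}\binom mj2^j\le2^{m/2-1}\,32^{m/20}\Big(1+\frac2{32}\Big)^m\le2^{m-1}.\]
It follows that $\E D\ge m/40$.

Fix $\ep$ and let $t$ be uniform in $[0,1]$. Put $\psi(v)=\lfloor\varphi_v(\ep)+t\rfloor$ on $U$, and $\psi=0$ elsewhere. Let $e\in E_U$ and $w=\varphi_{e^+}(\ep)-\varphi_{e^-}(\ep)$. The integer $\psi(e^+)-\psi(e^-)$ belongs to $\{\lfloor w\rfloor,\lceil w\rceil\}$ and has mean $w$. So it differs from the integer $\ep_e$ with probability at most $|\ep_e-w|$. At most $4|V|/160=m/80$ edges lie outside $E_U$. Therefore
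\[D(\ep)\le\frac m{80}+\sum_{e\in E_U}\big|\ep_e-(\varphi_{e^+}(\ep)-\varphi_{e^-}(\ep))\big|.\]
Taking expectations proves the lemma.
\end{proof}

\begin{proposition}\label{P:Crit}
Let $1\le r\le N$ be integers, $0<\tau\le1$, and $\delta,\Delta>0$. Let $G$ have girth greater than $N$, let $U$ be large, and let $J:\Gamma_U\to\M$ satisfy the following for all $c,c'\in\Gamma_U$.
\begin{itemize}
\item[{\rm(a)}] If $c-c'$ is a path of length $\ell\le r$, then $d(Jc,Jc')\le\Delta$. If $\ell=1$, then $d(Jc,Jc')\le\delta$.
\item[{\rm(b)}] If $c-c'$ is a path of length $\ell\in[r,N]$, then $d(Jc,Jc')\ge\tau\sqrt\ell$.
\item[{\rm(c)}] If $|c-c'|_1>N$, then $d(Jc,Jc')\ge2$.
\end{itemize}
Then there are $Z\subset J(\Gamma_U)$ and a $1$-Lipschitz map $f$ from $Z$ into the unit ball of $L_2$ such that, for every extension $F:\M\to L_1$ of $f$,
\begin{equation}\label{E:Crit}
\omega_F(\Delta)+\tau\sqrt r\le\frac1{320}\quad\Longrightarrow\quad\omega_F(\delta)\ge\frac\tau{320}.
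\end{equation}
\end{proposition}

\begin{proof}
Let $W$ be a maximal subset of $U$ whose points are at mutual graph distances at least $r$. Put $Z=J(\Gamma_W)$ and $f(Jc)=\chi_c$ for $c\in\Gamma_W$. By Observation~\ref{O:Path}, either (b) or (c) applies to any two distinct elements of $\Gamma_W$. Hence $f$ is well defined, and it is $1$-Lipschitz by \eqref{E:chi}.

Suppose that $F$ satisfies the assumption in \eqref{E:Crit}. For $c\in\Gamma_U$ put $H(c)=\overline{\chi_c}\,F(Jc)$. By maximality of $W$, there is a path $P$ of length less than $r$, possibly of length zero, such that $c+P\in\Gamma_W$. Thus
\[\|H(c)-1\|_{L_1}\le\|F(Jc)-F(J(c+P))\|_{L_1}+\|\chi_{c+P}-\chi_c\|_{L_1}\le\frac1{320}.\]
Write $\zeta_e=\exp(i\tau\ep_e)$. If $e\in E_U$ and $\pi(c)=e^-$, then
\[\|\zeta_eH(c+e)-H(c)\|_{L_1}=\|F(J(c+e))-F(Jc)\|_{L_1}\le\omega_F(\delta).\]

We now average with an invariant mean, a standard device in linearization arguments (cf.\ \cite{Lin64}). For $v\in U$, choose $c\in\pi^{-1}(v)$. Let $h_v$ be the value of a fixed invariant mean on $\Lambda$ at the function $z\mapsto H(c+z)$, which is bounded and takes values in a finite-dimensional space. By invariance, $h_v$ does not depend on the choice of $c$. The two inequalities above give
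\[\|h_v-1\|_{L_1}\le\frac1{320}\quad(v\in U),\qquad\|\zeta_eh_{e^+}-h_{e^-}\|_{L_1}\le\omega_F(\delta)\quad(e\in E_U).\]
We have $|\zeta_e-1|\le\tau$ and
\[(\zeta_e-1)+h_{e^+}-h_{e^-}=(\zeta_eh_{e^+}-h_{e^-})-(\zeta_e-1)(h_{e^+}-1).\]
Take imaginary parts and put $\varphi_v=-\operatorname{Im}h_v/\sin\tau$. For every $e\in E_U$ we get
\[\sin\tau\cdot\E\,|\ep_e-(\varphi_{e^+}-\varphi_{e^-})|\le\omega_F(\delta)+\frac\tau{320}.\]
By Lemma~\ref{L:Grad}, for some $e$ the left side is at least $(\sin\tau)/80\ge\tau/160$.
\end{proof}

\subsection{The criterion in Banach spaces}

\begin{definition}
Let $1/2<\beta\le1$. A Banach space $X$ has {\it property $(P_\beta)$} if there is $\kappa>0$ such that the following holds for every $N$. There are a connected $4$-regular graph $G$ of girth greater than $N$, a large set $U$, and a linear map $T:\R^E\to X$ with
\[\kappa\ell^\beta\le\|TP\|\le\ell^\beta\]
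for every path $P$ of length $\ell\le N$ starting in $U$.
\end{definition}

\begin{proposition}\label{P:Banach}
Let $X$ be an infinite-dimensional space with property $(P_\beta)$, and let $1\le q\le2$. There is a $1$-Lipschitz map from a subset of $X$ into the unit ball of $\ell_q$ all of whose extensions $F:X\to\ell_q$ satisfy
\[\inf_{0<t\le1}t^{-1/(2\beta)}\omega_F(t)>0.\]
\end{proposition}

\begin{proof}
Fix $\eta\in\{1,\frac12,\frac13,\dots\}$ and $r\in\N$, and put
\[\tau=\frac\eta{\sqrt r},\qquad s=\frac{2\eta}{\kappa r^\beta},\qquad\Delta=\frac{4\eta}\kappa,\qquad\delta=2s=\frac\Delta{r^\beta}.\]
Take $N\ge\max\{r,(12/s)^2\}$, and the corresponding $G$, $U$, and $T$.

Choose finitely many norm-one functionals $x_j^*$ with $\max_j|x_j^*(x)|\ge\|x\|/2$ on the range of $T$. By Dvoretzky's theorem there is a linear map $I$ from $\R^E$ into $\bigcap_j\ker x_j^*$ with $|b|_2/2\le\|Ib\|\le|b|_2$. Then
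\[\|Tb\|\le2\|Tb+Ib\|,\qquad|b|_2\le2\|Ib\|\le6\|Tb+Ib\|.\]
Put $J=s(T+I)$. For a path $P$ of length $\ell\le N$ starting in $U$ we have
\[\eta(\ell/r)^\beta=\frac{s\kappa\ell^\beta}2\le\|JP\|\le2s\ell^\beta.\]
This gives (a) and (b) of Proposition~\ref{P:Crit}. If $b\in\Z^E$ and $|b|_1>N$, then $|b|_2>\sqrt N$, so $\|Jb\|\ge s\sqrt N/6\ge2$. This gives (c).

Enumerate the pairs $(\eta,r)$. For the $n$-th pair we have obtained a map $f_n$ on a subset $Z_n$ of a finite-dimensional subspace $X_n$ of $X$. The corresponding space $L_q$ is $2$-isomorphic to a coordinate subspace of $\ell_q$. So there are operators $A_n:L_q\to\ell_q$ and $B_n:\ell_q\to L_q$ such that $B_nA_n$ is the identity, $\|A_n\|\le1$, and $\|B_n\|\le2$.

Choose $y_n\in X$ at distance at least $2$ from the span of $X_1,\dots,X_n$ and $y_1,\dots,y_{n-1}$. The sets $y_n+Z_n$ are at mutual distances at least $2$. Since $\|\cdot\|_{L_q}\le\|\cdot\|_{L_2}$, the formula $f(y_n+z)=A_nf_n(z)$ defines a $1$-Lipschitz map from their union into the unit ball of $\ell_q$.

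Let $F$ extend $f$. If $\omega_F(t)$ does not tend to $0$ as $t\to0$, there is nothing to prove. Otherwise fix $\eta$ with $2\omega_F(4\eta/\kappa)+\eta\le1/320$. The map $x\mapsto B_nF(y_n+x)$ extends $f_n$, and its modulus as a map into $L_1$ is at most $2\omega_F$. By \eqref{E:Crit},
\[2\omega_F(\Delta r^{-\beta})\ge\frac\eta{320\sqrt r}\qquad\text{for all }r\in\N.\]
Since $\Delta$ does not depend on $r$ and $\omega_F$ is nondecreasing, the conclusion follows.
\end{proof}

\section{Graphs of large girth in spaces with an ESA basis -- Proof of Theorem~\ref{T:Main}}\label{S:Main}

By Proposition~\ref{P:Banach}, it suffices to show that a non-superreflexive space $X$ has property $(P_1)$. Fix the ESA norm given by Theorem~\ref{T:BS} and an integer $N\ge2$, and put $k=4N+2$. We first work on the Cayley tree of a free group, and then pass to a finite graph. The group action and the averaging argument follow \cite{OAI26a}.

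\subsection{The construction on the tree}

By a {\it step function} we mean a finite linear combination of indicators of bounded intervals $[x,y)\subset\R$. Let $\|\psi\|$ be the ESA norm of the sequence of jumps of $\psi$, listed from left to right. By IS this is a norm. It is invariant under the action $g\psi=\psi\circ g^{-1}$ of increasing homeomorphisms of $\R$.

Let $\mathbb F$ be the free group with generators $\mathsf a,\mathsf b$. The generators and their inverses will be called {\it letters}. Label the four sets $[\frac j4,\frac{j+1}4)+\Z$, $0\le j\le3$, as $I_s$, where $s$ runs over the letters.

For a generator $s$, choose a component $[x,x+\frac14)$ of $I_{s^{-1}}$ and a component $[y,y+\frac34)$ of $\R\setminus I_s$ with $|x-y|\le\frac12$. Let $s$ act as the increasing homeomorphism which commutes with integer translations, sends $x,x+\frac14,x+1$ to $y,y+\frac34,y+1$, and is affine between these points. This defines an action of $\mathbb F$ on $\R$. For every letter $s$ and every $t\in\R$,
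\begin{equation}\label{E:Action}
s(I_{s^{-1}})=\R\setminus I_s,\qquad|s(t)-t|\le1.
\end{equation}

For a generator $s$ put $\psi_s=\one_{I_s\cap[0,k)}$ and $\psi_{s^{-1}}=-s^{-1}\psi_s$. Then, for every letter $s$,
\begin{equation}\label{E:Odd}
\|\psi_s\|=\lambda_k,\qquad s\psi_{s^{-1}}=-\psi_s.
\end{equation}
For a reduced word $w=s_1\cdots s_\ell$ write $g_j=s_1\cdots s_j$, with $g_0$ the identity, and put
\[\Psi_w=\sum_{j=1}^\ell g_{j-1}\psi_{s_j}.\]

\begin{lemma}\label{L:Tree}
If $1\le\ell\le N$, then $\|\Psi_w\|\ge\ell\lambda_k/4$.
\end{lemma}

\begin{proof}
Let $w$ contain $\ell_+$ generators and $\ell_-$ inverses of generators. By \eqref{E:Action}, on $[1,k-1)$ the function $\psi_s$ equals $\one_{I_s}$ if $s$ is a generator, and $\one_{I_s}-1$ otherwise. Hence
\[\Psi_w=\sum_{j=1}^\ell\one_{g_{j-1}I_{s_j}}-\ell_-\qquad\text{on }[N,k-N).\]
The sets $g_{j-1}I_{s_j}$ are nonempty, proper, and $1$-periodic. They decrease with $j$, because $s_{j+1}\ne s_j^{-1}$ implies
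\[s_jI_{s_{j+1}}\subset s_j(\R\setminus I_{s_j^{-1}})=I_{s_j}.\]
So there are $x\in[N,N+1)$ and $x'\in(x,x+1)$ such that
\[\Psi_w(x+i)=\ell_+,\qquad\Psi_w(x'+i)=-\ell_-\qquad(i=0,\dots,2N).\]

Add together the jumps of $\Psi_w$ in each of the intervals, closed on the right, into which these points divide $\R$. By SA and IS,
\[\|\Psi_w\|\ge\|(\ell_+,-\ell,\ell,\dots,\ell,-\ell,\ell_-)\|,\]
where $-\ell$ occurs $2N+1=k/2$ times. By ESA, the right side is the norm of $k/2$ consecutive copies of $(\ell_+,-\ell_+,-\ell_-,\ell_-)$. We may erase either all the blocks $(\ell_+,-\ell_+)$ or all the blocks $(-\ell_-,\ell_-)$. Thus
\[\|\Psi_w\|\ge\max\{\ell_+,\ell_-\}\,\lambda_{k/2}\ge\frac\ell2\cdot\frac{\lambda_k}2.\qedhere\]
\end{proof}

\subsection{Passing to a finite graph}

Let $S_0$ be the set of jump points of the four functions $\psi_s$. Let $S$ be the union of the sets $gS_0$ over all words $g$ of length at most $N$, and put $A_s=\{x\in S:sx\in S\}$. A {\it chart} is a strictly increasing map $\varphi:S\to\N$.

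If all jumps of $\psi$ lie in $S$, let $\varphi_*\psi\in c_{00}$ be obtained by placing the jump at $x$ in the coordinate $\varphi(x)$. The map $\varphi_*$ is linear, and $\|\varphi_*\psi\|=\|\psi\|$.

\begin{lemma}\label{L:Charts}
For every $\gamma>0$ there are a finite set $\Sigma$ with a right action of $\mathbb F$, and charts $(\varphi_u)_{u\in\Sigma}$, such that for each letter $s$ the identity
\begin{equation}\label{E:Match}
\varphi_{us}(x)=\varphi_u(sx)\qquad(x\in A_s)
\end{equation}
holds for all but at most $\gamma|\Sigma|$ points $u$.
\end{lemma}

\begin{proof}
Let $\mathcal A_s$ be the family of subsets of $\N$ of cardinality $|A_s|$. To a chart $\varphi$ associate the vector
\[z_\varphi=\big(\delta_{\varphi(A_s)}-\delta_{\varphi(sA_s)}\big)_{s=\mathsf a,\mathsf b}\in\ell_1(\mathcal A_{\mathsf a})\oplus_1\ell_1(\mathcal A_{\mathsf b}).\]
The closed convex hull of these vectors contains $0$. Otherwise, by the Hahn--Banach theorem, there would be bounded functions $h_s$ on $\mathcal A_s$ with
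\[\sum_{s=\mathsf a,\mathsf b}\big(h_s(\varphi(A_s))-h_s(\varphi(sA_s))\big)\ge1\qquad\text{for all }\varphi.\]
By Ramsey's theorem there is an infinite subset of $\N$ on whose subsets each $h_s$ oscillates by less than $1/2$. A chart with values in this set gives a contradiction.

Taking rational coefficients, we find a finite family $(\varphi_u)_{u\in\Sigma}$, with repetitions allowed, such that the average of the $z_{\varphi_u}$ has norm less than $\gamma$. For each generator $s$ there is then a permutation $u\mapsto us$ of $\Sigma$ with $\varphi_{us}(A_s)=\varphi_u(sA_s)$ for all but at most $\gamma|\Sigma|$ points. Two strictly increasing maps on $A_s$ with the same range coincide, so \eqref{E:Match} holds at these points. Finally, $sA_s=A_{s^{-1}}$, so \eqref{E:Match} for $(u,s)$ is equivalent to \eqref{E:Match} for $(us,s^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
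Apply Lemma~\ref{L:Charts} with $\gamma=4^{-N-1}/160$. Let $Q$ be a finite quotient of $\mathbb F$ in which no nonempty reduced word of length at most $N$ is trivial. Let $V=\Sigma\times Q$ with the diagonal action, and give each $v\in V$ the chart $\varphi_v$ of its first coordinate. Draw an edge from $v$ to $vs$ for each generator $s$. The resulting graph is $4$-regular and has girth greater than $N$. Define $T$ on its edges by
\begin{equation}\label{E:T}
T(v,vs)=\lambda_k^{-1}(\varphi_v)_*\psi_s.
\end{equation}
Every edge is mapped to a unit vector.

If \eqref{E:Match} holds for $(v,s)$, then \eqref{E:T} is also valid when $s$ is the inverse of a generator. Indeed, the step from $v$ to $vs$ is then a reversed edge, and by \eqref{E:Odd},
\[-(\varphi_{vs})_*\psi_{s^{-1}}=-(\varphi_v)_*(s\psi_{s^{-1}})=(\varphi_v)_*\psi_s.\]

Let $U$ consist of those $v$ for which \eqref{E:Match} holds at $(vg,s)$ for all words $g$ of length less than $N$ and all letters $s$. Since $v\mapsto vg$ is a bijection, the choice of $\gamma$ makes $U$ large.

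A path $P$ of length $\ell\le N$ from $v\in U$ is described by a reduced word $w$. Repeated use of \eqref{E:Match} gives $\varphi_{vg_j}(x)=\varphi_v(g_jx)$ for $x\in S_0$ and $j\le\ell$, because all the intermediate points $s_i\cdots s_jx$ belong to $S$. Hence $TP=\lambda_k^{-1}(\varphi_v)_*\Psi_w$. By Lemma~\ref{L:Tree},
\[\ell/4\le\|TP\|\le\ell.\]
Pass to a component in which $U$ is large, and use finite representability to map the range of $T$ into $X$ with distortion at most $2$. This shows that $X$ has $(P_1)$ with $\kappa=1/8$. Proposition~\ref{P:Banach} completes the proof.
\end{proof}

\section{A uniformly convex space of type 2 -- Proof of Theorem~\ref{T:UC}}\label{S:UC}

We shall construct a norm of type 2 on $\R^E$ in which the edges are bounded vectors and the short paths are bounded functionals. We then interpolate this norm with $|\cdot|_2$. The norm is defined by families of disjoint paths, in the spirit of the James tree space \cite{Jam74}.

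For $a\in c_{00}$ and $m\in\N$, let $K(a,m)$ be the maximum of $\sum_j|\sum_{i\in I_j}a_i|$ over all families of at most $m$ disjoint intervals $I_j\subset\N$. Put
\[\|a\|_{\rm PX}=\Big(\sum_{j=0}^\infty2^{-3j}K(a,2^j)^4\Big)^{1/4}.\]
This norm is SA, and hence ESA.

\begin{theorem}[Pisier and Xu \cite{PX87}; see also {\cite[Chapter 12]{Pis16}}]\label{T:PX}
The norm $\|\cdot\|_{\rm PX}$ has type $2$.
\end{theorem}

In these sources the result is stated for the real interpolation space $(v_1,\ell_\infty)_{3/4,4}$, where $v_1$ is the space of sequences of bounded variation. Our formulation is obtained by passing from $a$ to its sequence of partial sums. The $K$-functional of that sequence at $m$ is equivalent to $K(a,m)$, with absolute constants.

Fix $N\in\N$. For a finite graph $G$ and $x\in\R^E$, let $K_G(x,m)$ be the maximum of $\sum_j|\langle x,P_j\rangle|$ over all families of at most $m$ pairwise edge-disjoint paths of length at most $N$. Put
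\[[x]_G=\Big(\sum_{j=0}^\infty2^{-3j}K_G(x,2^j)^4\Big)^{1/4},\qquad\|x\|_G=|x|_2+[x]_G.\]
For $n\in\N$ we have $K_G(x,nm)\le nK_G(x,m)$, and the same holds for $K$.

\subsection{Forests}

\begin{lemma}\label{L:Forest}
For every finite forest $\Phi$ there is a linear map $R:\R^{E(\Phi)}\to c_{00}$ with
\[\tfrac18[x]_\Phi\le\|Rx\|_{\rm PX}\le4[x]_\Phi.\]
\end{lemma}

\begin{proof}
Choose a root in each component. We may assume that the edges are oriented away from the roots, and we call this direction {\it down}. For each vertex $v$ whose depth is divisible by $N$, let $\Phi_v$ be the tree formed by $v$ and its descendants at distance at most $N$. These trees partition the edges of $\Phi$.

Traverse each $\Phi_v$ in depth-first order, writing $x_e$ when the edge $e$ is descended and $-x_e$ when it is ascended. Let $Rx$ be the concatenation of the resulting sequences. The complete tour of any $\Phi_v$, or of any of its branches, is a block with zero sum. It suffices to prove
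\[\tfrac18K_\Phi(x,m)\le K(Rx,m)\le4K_\Phi(x,m).\]

For the right inequality, consider $m$ disjoint intervals. After erasing the complete tours of trees $\Phi_v$ which they contain, we are left with at most $2m$ disjoint intervals, each inside one tour. The sum over such an interval is $\langle x,P\rangle$, where $P$ joins the initial and final positions of that part of the tour.

The path $P$ consists of an ascending part and a descending part, each of length at most $N$. Every edge of the descending part is descended during the interval, and each edge is descended only once in all the tours. So the descending parts of these paths are pairwise edge-disjoint. The same holds for the ascending parts. Hence $K(Rx,m)\le2K_\Phi(x,2m)\le4K_\Phi(x,m)$.

For the left inequality, consider $m$ edge-disjoint paths of length at most $N$. Cut each of them at its highest vertex and at depths divisible by $N$. Up to orientation, we get at most $4m$ descending paths, each contained in one tree $\Phi_v$.

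Suppose that $n\ge1$ of them lie in $\Phi_v$, and let $\Theta$ be the union of the paths from $v$ to their lower ends. Fewer than $n$ vertices have two or more children in $\Theta$. Cut our paths at these vertices. A vertex is interior to at most one of the paths, so at most $2n$ pieces result.

To each piece assign the interval of the tour from the descent of its first edge to the descent of its last edge. This interval consists of the descents of the edges of the piece, and of complete tours of side branches attached at its interior vertices. These branches contain no edges of $\Theta$. Thus the intervals are pairwise disjoint, and the sum over each is the sum of $x$ along the corresponding piece. Hence $K_\Phi(x,m)\le K(Rx,8m)\le8K(Rx,m)$.
\end{proof}

\subsection{Graphs of large girth}

\begin{lemma}\label{L:Type}
For every $N$ there is $g(N)$ such that, if $G$ is $4$-regular and has girth greater than $g(N)$, then the type $2$ constant of $\|\cdot\|_G$ is bounded by an absolute constant.
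\end{lemma}

\begin{proof}
In this proof $C$ denotes absolute constants. Let $\mathcal P$ be the set of paths of length between $1$ and $N$. The number of such paths through an edge is bounded in terms of $N$. So there is $B=B(N)\ge1$ with
\[\sum_{P\in\mathcal P}\langle x,P\rangle^2\le B|x|_2^2\qquad(x\in\R^E).\]
Put $g(N)=NB^3$.

Let $\sum_i\|x_i\|_G^2=1$, and put $\sigma_P^2=\sum_i\langle x_i,P\rangle^2$. Then $\sum_P\sigma_P^2\le B$. Call $P$ {\it heavy} if $\sigma_P>1/B$, and {\it light} otherwise. There are at most $B^3$ heavy paths. Their union $\Phi$ has at most $g(N)$ edges, and is therefore a forest. Put
\[L(x)=\Big(\sum_{P\text{ light}}|\langle x,P\rangle|^3\Big)^{1/3}.\]
By H\"older's inequality, $K_G(x,m)\le K_\Phi(x|_\Phi,m)+m^{2/3}L(x)$. Since $\sum_j2^{-3j+8j/3}<\infty$, it follows that
\begin{equation}\label{E:Split}
\|x\|_G\le|x|_2+[x|_\Phi]_\Phi+C\,L(x).
\end{equation}

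Apply this to $\xi=\sum_i\ep_ix_i$, with independent random signs $\ep_i$. We have $\E|\xi|_2\le1$. Every path in $\Phi$ is a path in $G$, so $[x_i|_\Phi]_\Phi\le[x_i]_G$. By Lemma~\ref{L:Forest} and Theorem~\ref{T:PX}, this gives $\E[\xi|_\Phi]_\Phi\le C$. By Khintchine's inequality,
\[\E L(\xi)^3\le C\sum_{P\text{ light}}\sigma_P^3\le\frac CB\sum_P\sigma_P^2\le C.\]
Thus \eqref{E:Split} yields $\E\|\xi\|_G\le C$. By Kahane's inequality, this is the required estimate.
\end{proof}

\subsection{Interpolation}

\begin{proof}[Proof of Theorem~\ref{T:UC}]
For each $N$ choose a connected $4$-regular graph $G_N=(V_N,E_N)$ of girth greater than $g(N)\ge N$. Define $\|\cdot\|_{G_N}$ on $\mathbb C^{E_N}$ by the same formulas, using paths of length at most $N$. Considering real and imaginary parts, we see that the type 2 constants remain bounded.

Let $X_0$ be the $\ell_2$-sum of these spaces, and let $X_1\supset X_0$ be the Hilbert space which is the $\ell_2$-sum of the spaces $(\mathbb C^{E_N},|\cdot|_2)$. Put $p'=p/(p-1)$ and $\theta=2/p'$, so that $1-\theta/2=1/p$. We take the complex interpolation space
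\[X=[X_0,X_1]_\theta.\]
We use the standard interpolation theorems for operators and for vector-valued $L_p$-spaces \cite[Chapters 4 and 5]{BL76}.

Both $X_0$ and $X_1$ have type 2. Interpolating the operator $(x_i)\mapsto\sum\ep_ix_i$, we see that $X$ has type 2. Interpolating the triangle inequality in $X_0$ with the parallelogram identity in $X_1$ gives Clarkson's inequality in $X$:
\[\Big(\frac{\|x+y\|^{p'}+\|x-y\|^{p'}}2\Big)^{1/p'}\le\big(\|x\|^p+\|y\|^p\big)^{1/p}.\]
Therefore $X$ is uniformly convex and has modulus of smoothness of power type $p$. By \cite{NPSS06}, it has Markov type $p$.

Let $P$ be a path of length $\ell\le N$ in $G_N$. An edge has norm at most $3$ in $X_0$, so
\[\|P\|_X\le(3\ell)^{1-\theta}\ell^{\theta/2}\le3\ell^{1/p}.\]
The functional $\langle\cdot,P\rangle$ has norm at most $1$ on $X_0$, and norm $\sqrt\ell$ on $X_1$. Its norm on $X$ is thus at most $\ell^{\theta/2}$. Since $\langle P,P\rangle=\ell$, we get $\|P\|_X\ge\ell^{1/p}$. Hence $X$ has property $(P_{1/p})$, with $U=V_N$ and $\kappa=1/3$. Proposition~\ref{P:Banach} gives (1).

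Finally, suppose that $X$ has Markov type $p_1\in(p,2]$. The map in (1) for $q=2$ is bounded and Lipschitz, and hence $(p_1/2)$-H\"older. By \eqref{E:Ball}, applied to the metric $\|x-y\|^{p_1/2}$, it has a $(p_1/2)$-H\"older extension. This contradicts (1), and proves (2).
\end{proof}

\section{A converse to Ball's theorem -- Proof of Theorem~\ref{T:Converse}}\label{S:Conv}

Summing over coordinates gives $M_2(\ell_2(\M))=M_2(\M)$, so the upper estimate follows from \eqref{E:Ball}.

For the lower estimate, fix a symmetric stochastic $k\times k$ matrix $A$, the associated stationary chain $(Z_s)$, points $x_1,\dots,x_k\in\M$, and $t\in\N$. Put
\[\rho(s)=\big(\E\,d(x_{Z_s},x_{Z_0})^2\big)^{1/2},\qquad L=\frac{\rho(t)}{\sqrt t\,\rho(1)}.\]
We may assume that $\rho(t)>0$, and hence $\rho(1)>0$. It suffices to prove that $\ext(\ell_2(\M))\ge L/6400$. Fix
\[r=2t+2,\qquad\tau=\frac1{7000r},\qquad N\ge\max\{r,(L/\tau)^2\}.\]
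We turn the chain, in four steps, into a map satisfying the assumptions of Proposition~\ref{P:Crit}.

\medskip\noindent{\bf Step 1: a chain which is fast at all times between $r$ and $N$.}
Put $m=(N+1)^2$ and $\gamma=1/(t+1)$. A state of the new chain consists of $(i_1,\dots,i_m)\in\{1,\dots,k\}^m$ and a pointer $j\in\{1,\dots,m\}$. With probability $1-\gamma$ the chain makes a {\it move}, in which $i_j$ takes one step according to $A$. With probability $\gamma$ it makes a {\it switch}, in which $j$ is resampled uniformly. The transition matrix is symmetric.

Map each state to $(x_{i_1},\dots,x_{i_m})\in\M^m$, with the $\ell_2$-product metric. Let $D(\ell)^2$ be the mean square displacement after $\ell$ steps, starting from the uniform distribution. Then $D(1)<\rho(1)$.

Let $r\le\ell\le N$. Given the times of the switches, the initial and resampled pointer values are all distinct with probability at least $1/2$. On this event, each run of $s$ moves between two successive switches contributes $\rho(s)^2$ to the conditional mean square displacement. For $0\le s\le t$, the expected number of such runs is
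\[(\ell-s-1)\gamma^2(1-\gamma)^s\ge\frac{\ell\gamma^2}6.\]
Also, $\rho(t)\le\rho(s)+\rho(t-s)$ implies $\sum_{s=0}^t\rho(s)^2\ge(t+1)\rho(t)^2/4$. Therefore
\[D(\ell)^2\ge\frac{\ell\rho(t)^2}{48(t+1)}>\frac{\ell L^2\rho(1)^2}{100}.\]

\medskip\noindent{\bf Step 2: concentration.}
Run $n$ independent copies of this chain simultaneously. This is a chain on a finite set $\Sigma$ with a symmetric transition matrix $A'$, together with a map $y:\Sigma\to\M^{mn}$. Let $Y_j$ be its position in $\M^{mn}$ at time $j$, and put $\sigma=\rho(1)\sqrt n$. By the law of large numbers, for large $n$ the following holds with probability at least $1-4^{-N}/160$:
\begin{equation}\label{E:Conc}
d(Y_{j-1},Y_j)\le\sigma\quad(1\le j\le N),\qquad d(Y_0,Y_\ell)\ge\frac{L\sigma\sqrt\ell}{10}\quad(r\le\ell\le N).
\end{equation}
Fix a point $o'\ne o$ in $\M$, and take $n$ so large that also $\sigma\ge d(o,o')$.

\medskip\noindent{\bf Step 3: a graph of large girth.}
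Let $G_0$ be a $4$-regular graph of girth greater than $N$. By Birkhoff's theorem there is a random permutation of $\Sigma$ which sends $i$ to $j$ with probability $A'_{ij}$. Its inverse has the same property, since $A'$ is symmetric. Take an independent copy $\nu_e$ of this permutation for each edge $e$ of $G_0$. On $V(G_0)\times\Sigma$, join $(e^-,i)$ to $(e^+,\nu_e(i))$. We obtain a random cover of $G_0$, which is $4$-regular and has girth greater than $N$. Put $y(v,i)=y(i)$.

Lift a fixed path of length $N$ in $G_0$, starting at a uniformly chosen point of the fiber. Its edges are distinct, so the second coordinates along the lift form the chain of Step 2. There are at most $4^N$ paths of length $N$ from each vertex. Let $U$ be the set of vertices of the cover such that the values of $y$ satisfy \eqref{E:Conc} along every path of length $N$ starting there. The expected proportion of vertices outside $U$ is at most $1/160$.

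Fix a realization, and a component $G=(V,E)$ of it, in which $U$ is large. Every shorter path from a vertex of $U$ extends to one of length $N$, so it satisfies the corresponding part of \eqref{E:Conc}.

\medskip\noindent{\bf Step 4: the map $J$.}
For $a\in\Z$, let $B(a)$ be the set of integers in $(0,a]$ if $a\ge0$, and in $(a,0]$ if $a<0$. Then $|B(a)\mathbin\triangle B(a')|=|a-a'|$. Encode $c\in\Z^E$ by the family, indexed by $E\times\Z$, which equals $o'$ at $(e,j)$ when $j\in B(c_e)$, and equals $o$ elsewhere. Repeat each coordinate $\lfloor\sigma^2/d(o,o')^2\rfloor$ times. This gives a map $\iota:\Z^E\to\ell_2(\M)$ with
\[\tfrac12\sigma\,|c-c'|_1^{1/2}\le d(\iota c,\iota c')\le\sigma\,|c-c'|_1^{1/2}.\]
For $c\in\Gamma_U$ define
\[Jc=(y(\pi(c)),\iota c)\in\M^{mn}\times\ell_2(\M)=\ell_2(\M).\]

Multiply the metric of $\ell_2(\M)$ by $10\tau/(L\sigma)$, which does not change its extension constant. If $c-c'$ is a path of length $\ell\le N$, then \eqref{E:Conc} gives $d(Jc,Jc')\le20\tau\ell/L$, and also $d(Jc,Jc')\ge\tau\sqrt\ell$ when $\ell\ge r$. If $|c-c'|_1>N$, then $d(Jc,Jc')\ge5\tau\sqrt N/L\ge2$. Thus Proposition~\ref{P:Crit} applies with $\delta=20\tau/L$ and $\Delta=r\delta$.

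Suppose that $\ext(\ell_2(\M))<K<L/6400$. Since $L_2$ is isometric to a $1$-complemented subspace of $\ell_2$, the map given by Proposition~\ref{P:Crit} has a $K$-Lipschitz extension $F$ with values in $L_2$. It is also $K$-Lipschitz as a map into $L_1$. Then
\[\omega_F(\Delta)+\tau\sqrt r\le21\tau r<\frac1{320},\qquad\omega_F(\delta)\le\frac{20K\tau}L<\frac\tau{320},\]
contrary to \eqref{E:Crit}. This completes the proof of Theorem~\ref{T:Converse}.\qed

\end{document}
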